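# The Gersten conjecture for Witt groups, and for invertible finite coefficients, over all regular local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gersten–Witt complex of every regular local ring containing 1/2 is exact. We also prove Gersten's conjecture for étale cohomology and for algebraic K-theory over every regular local ring, with finite coefficients of invertible order. The new case is that of ramified rings of mixed characteristic.

## 1. Introduction

Let $R$ be a regular local ring with fraction field $K$. Put $X=\operatorname{Spec}R$, and let $X^{(c)}$ be the set of points of codimension $c$.

**Theorem A.** *If $2\in R^\times$, the Gersten–Witt complex of Balmer and Walter is exact:*
$$0\to W(R)\to W(K)\to\bigoplus_{x\in X^{(1)}}W(\kappa(x))\to\bigoplus_{x\in X^{(2)}}W(\kappa(x))\to\cdots$$

This is Pardon's conjecture [Par], in the form given in [BW]. It is the question with which Mandal and Sane open their work on dévissage [MS]. It includes purity: a Witt class over $K$ that is unramified in codimension one comes from $R$. We deduce it from the first of the next two theorems.

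**Theorem B.** *Let $n$ be invertible in $R$, and let $\mathcal L$ be a locally constant constructible étale sheaf of $\mathbb Z/n$-modules on $X$. For every $j$, the following complex is exact:*
$$0\to H^j_{\text{ét}}(R,\mathcal L)\to H^j(K,\mathcal L)\to\bigoplus_{x\in X^{(1)}}H^{j-1}(\kappa(x),\mathcal L(-1))\to\cdots$$

**Theorem C.** *Let $n$ be invertible in $R$. For every $j$, the following complex is exact:*
$$0\to K_j(R;\mathbb Z/n)\to K_j(K;\mathbb Z/n)\to\bigoplus_{x\in X^{(1)}}K_{j-1}(\kappa(x);\mathbb Z/n)\to\cdots$$

The ring need not be unramified, henselian or excellent, and its residue field is arbitrary. Sheafifying Theorem B gives flasque resolutions, and so extends Bloch–Ogus theory to regular schemes.

**Corollary D.** *Let $T$ be a regular noetherian scheme of finite dimension on which $n$ is invertible. The $E_2$-terms of the coniveau spectral sequence of $\mu_n^{\otimes i}$ are the groups $H^c_{\rm Zar}(T,\mathcal H^j(\mu_n^{\otimes i}))$. They vanish for $c>j$, and*
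$$CH^c(T)/n\cong H^c_{\rm Zar}(T,\mathcal H^c(\mu_n^{\otimes c})).$$

### Earlier results

Theorem A was known in the following cases:

- in dimension at most 4 (Balmer–Walter [BW]);
- for rings containing a field (Balmer–Gille–Panin–Walter [BGPW]);
- for unramified rings and rings geometrically regular over a discrete valuation ring (Jacobson [J2], Gille–Panin [GP]);
- for excellent rings, after tensoring the complex with $\mathbb Z[1/2]$ (Jacobson [J1]).

A very recent preprint of Tursunbaev [Tu] proves injectivity of $W(R)\to W(K)$ in general. This is exactness at the first term.

Theorems B and C were known for rings containing a field [BO, Q, Pan, PZ]. For K-theory and for the sheaves $\mu_n^{\otimes i}$, they were known for rings essentially smooth over a discrete valuation ring, and in the unramified case [Gt, GL, Ge, Sk]. For general ramified rings there were partial results: injectivity for henselian rings and étale exactness for henselian rings of dimension two [Sa, Fe2], and exactness at the first two terms for integral $K_2$ [Li].

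The hypothesis on $n$ cannot be dropped. Feld [Fe1] shows that Theorem C fails for $n=3$ in residue characteristic 3. Counterexamples to the integral conjecture are given in [OA].

### Method

We use no presentation lemma. Let $\alpha$ be a cohomology class of positive degree in a Gersten complex on $X$. The proof that $\alpha=0$ has three steps.

1. On an alteration $Y\to X$, the support of $\alpha$ lies in a normal crossings divisor. By induction on dimension, $\alpha$ then becomes a Zariski cohomology class on $Y$ (§3).
2. After a further alteration, this class is pulled back from an open subset of a *smooth* projective $X$-scheme (§5). That scheme is built from a finite quotient of a Galois group. This is the main new construction.
3. Such a class has zero push-forward to $X$, by a linkage argument (§4).

Step 3 cuts a blow-up by general hypersurfaces. This device goes back to Hironaka [Hi]. Panin–Pimenov [PP] use it as a moving lemma, and Tursunbaev [Tu] combines it with Gabber's alterations and Popescu's approximation theorem. We need a version that preserves the push-forward of a cohomology class, where [Tu] preserves the parity of a degree.

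The norm argument in §3 adapts that of Gillet [Gt]. Testing ramification on subgroups of a finite group is familiar from work on Noether's problem by Bogomolov and Peyre [Pe]. Section 7 follows Jacobson's strategy [J2], and §8 is Panin's limit argument [Pan].

## 2. Preliminaries

### 2.1. Theories

Theorems B and C split into primary parts, so fix a prime $\ell$ invertible in $R$. A *theory* over $R$ is a family $(H_m)_{m\in\mathbb Z}$ of functors on $R$-schemes of one of the forms
$$H_m(T)=H^{j+m}_{\text{ét}}(T,\mathcal L(m))\qquad\text{or}\qquad H_m(T)=K_{j+m}(T;\mathbb Z/n).$$
Here $j\in\mathbb Z$, $n$ is a power of $\ell$, $\mathcal L$ is as in Theorem B, and K-theory is connective. Write $H=H_0$. For regular $T$, let $A^c(T)$ be the cohomology of the Gersten complex
$$C^c(T)=\bigoplus_{t\in T^{(c)}}H_{-c}(\kappa(t)).$$
We use two standard facts.

**(H1)** Regular pairs have localization sequences, compatible with transversal base change. The complexes $C^\bullet(T)$, for varying $j$, are the rows of the coniveau spectral sequence. This follows from absolute purity [ILO, XVI] and from [Q]. In particular, if $T$ has finite dimension and $A^c(T)=0$ for all $c>0$ and all $j$, then $H(T)=A^0(T)$.

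**(H2)** $H$ commutes with filtered colimits of rings, and $H(O)=H(O/I)$ for every henselian pair $(O,I)$ [Ga1, Ga2].

Thus Theorems B and C amount to the vanishing of $A^c(R)$ for all $c>0$ and all theories. If $B$ is regular and $t$ defines a regular divisor, there is an exact sequence
$$\cdots\to A^{c-1}(B/t)\to A^c(B)\to A^c(B[1/t])\to A^c(B/t)\to\cdots\tag{1}$$
On $B/t$ it uses the shifted theory $(H_{m-1})$.

**Lemma 2.1.** *There are a connected finite étale Galois cover $X_0\to X$, with group $G_0$, and a contravariant functor $h$ from finite groups over $G_0$ to abelian groups, with the following property. Extend $h$ to profinite groups by continuity, and let $O$ be a henselian local $R$-algebra. Every $\Delta$-torsor over $O$ with an equivariant $X$-morphism to $X_0$ defines a map $h(\Delta)\to H(O)$, natural in $O$, $\Delta$ and the torsor. For the universal cover, $h(\pi_1O)\to H(O)$ is bijective.*

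*Proof.* For étale cohomology, let $X_0$ trivialize $\mathcal L$, and let $h$ be group cohomology in degree $j$.

For K-theory we may assume $j\ge0$. Let $\mathcal E$ be the étale sheafification of $\tau_{\le2j}(K/n)$. By [Ga1, Su], it is compatible with pullback, and its nonzero homotopy sheaves are $\mu_n^{\otimes i}$ in degree $2i$, for $0\le i\le j$.

Choose a prime $p\ne\ell$ such that $R$ is a $\mathbb Z_{(p)}$-algebra. The universal cover of $\operatorname{Spec}\mathbb Z_{(p)}$ has no higher cohomology with $\mathbb Z/\ell$ coefficients. Indeed, it is a simply connected limit of semilocal Dedekind schemes, its closed points have algebraically closed residue fields, and its function field contains $\mu_{\ell^\infty}$ and so has $\mathrm{cd}_\ell\le1$. Obstruction theory along the finite Postnikov tower therefore shows that $\mathcal E$ is the twist of a constant sheaf, with value $\mathsf E$, by an action of the Galois group of a finite étale cover. Pull this cover back to $X$, take a component $X_0$, and put $h(\Delta)=\pi_j(\mathsf E^{h\Delta})$.

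It remains to show that $K_j(O;\mathbb Z/n)\to\pi_jR\Gamma(O,\mathcal E)$ is bijective. By rigidity we may take $O$ to be a field $F$. Let $K'$ be the quotient of $K/n$ by the part of weight $>j$ in the motivic filtration [FS]. The graded piece $\mathbb Z/n(i)(F)[2i]$ has homotopy in degrees $\ge i$, so $K_j(F;\mathbb Z/n)=\pi_jK'(F)$. The étale sheafification of $K'$ is $\mathcal E$. By the Beilinson–Lichtenbaum theorem [V], the cofibre of $K'(F)\to R\Gamma(F,\mathcal E)$ has graded pieces
$$(\tau^{>i}R\Gamma(F,\mu_n^{\otimes i}))[2i],\qquad 0\le i\le j.$$
These have homotopy in degrees $\le j-1$, which proves the claim. ∎

### 2.2. Two sheaves

Let $\mathcal U$ be the Nisnevich sheafification of $H$, and let $\mathcal U_T$ be its restriction to the Zariski site of $T$. **All sheaf cohomology below is Zariski cohomology, unless marked otherwise.**

If $O$ is henselian regular local with residue field $\kappa$, then $H(O)\to H(\operatorname{Frac}O)$ is injective. Indeed, its composite with iterated specialization along a regular system of parameters is the isomorphism $H(O)\to H(\kappa)$.

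Hence, for $T$ regular and integral, $\mathcal U_T$ is a subsheaf of the constant sheaf $H(\kappa(T))$. A class lies in $\mathcal U(T)$ exactly when, for every $t\in T$, its restriction to $\operatorname{Frac}\mathcal O^h_{T,t}$ comes from $H(\mathcal O^h_{T,t})$. For such $T$, let $\mathcal F_T\subset\mathcal U_T$ be the subsheaf generated by the images of the groups $H(U)$, with $U\subset T$ open.

### 2.3. Cycles

**From now until §8, $R$ is essentially of finite type over $\mathbb Z$.** Let $d=\dim R$, and let $k$ be its residue field.

For a point $t$ of a finite type $X$-scheme $T$, lying over $x\in X$, put
$$\dim t=\dim\overline{\{x\}}+\operatorname{trdeg}(\kappa(t)/\kappa(x)).$$
Dimensions of $X$-schemes refer to this function. For proper $X$-schemes it gives the Krull dimension.

The groups $H_*(\kappa(t))$ form a cycle module. Let $A_i(T)$ be the homology of its cycle complex $C_i(T)=\bigoplus_{\dim t=i}H_*(\kappa(t))$. This is a sum of rows of the niveau spectral sequences of étale homology or of G-theory; see [JSS, Q]. If $T$ is regular of pure dimension $d$, then $A^c(T)$ is a graded summand of $A_{d-c}(T)$.

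We use Rost's basic operations: proper push-forward, smooth pullback, multiplication by units and boundary maps. We also use their compatibilities and homotopy invariance [Ro, §§3–5, 8.6]. For excellent base schemes, see [DFJ].

The $C_i$ are flasque sheaves on $T$. An $i$-cycle $z=\sum n_t[t]$ defines a map
$$\mathcal U_T\to C_i,\qquad\gamma\mapsto\sum n_t\,\gamma(t).$$
Its image consists of cycles, because a section of $\mathcal U$ over a discrete valuation ring has zero residue. Taking cohomology gives
$$H^c(T,\mathcal U)\to A_{i-c}(T),\qquad\beta\mapsto\beta\cap z.$$

**Lemma 2.2.** *Let $\beta\in H^c(T,\mathcal U)$.*

(a) *If $q:T'\to T$ is proper and $z$ is a cycle on $T'$, then $q_*(q^*\beta\cap z)=\beta\cap q_*z$.*

(b) *Let $T$ be proper over $\mathbb A^1_X$, with coordinate $\lambda$. Let $z$ be a $(d+1)$-cycle with no component in $\lambda=0$ or $\lambda=1$. For $a=0,1$, let $z_a$ be the divisor of $\lambda-a$ on $z$, a cycle on the fibre $T_a$. Then $\beta\cap z_0$ and $\beta\cap z_1$ have the same push-forward to $X$.*

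*Proof.* (a) The two maps $\mathcal U_T\to C_i$ agree, since corestriction after restriction is multiplication by the degree.

(b) Put $s_a=\partial\circ\{\lambda-a\}$. This is a map of complexes of sheaves from the cycle complex of $T$ to that of $T_a$. The formula $\partial_v(\{u\}\gamma)=v(u)\bar\gamma$, for $\gamma$ a section of $\mathcal U$ over a discrete valuation ring, gives $s_a(\beta\cap z)=\beta\cap z_a$. The maps $s_a$ commute with proper push-forward. On $A_*(\mathbb A^1_X)$, both are inverse to the homotopy invariance isomorphism. ∎

An *$\ell'$-alteration* is a projective, dominant, generically finite map of integral schemes whose degree is prime to $\ell$. We use Gabber's theorem [ILO, X, 2.1 and 2.4] in the following form, obtained by spreading out. If $T$ is integral and projective over $X$, and $Z\subsetneq T$ is closed, there is an $\ell'$-alteration $T'\to T$ with $T'$ regular such that the preimage of $Z$ lies in a strict normal crossings divisor.

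**Lemma 2.3.** *Let $Z\subset X$ be closed and reduced of pure dimension $i$, and let $\alpha\in A_i(Z)$. Let $f:Y\to X$ be an $\ell'$-alteration of degree $\delta$, with $Y$ regular. Then $f_*\alpha'=\delta\alpha$ for some $\alpha'\in A_i(f^{-1}Z)$.*

*Proof.* Embed $Y$ in $\mathbb P^m_X$. The embedding is regular of codimension $m$; let $N$ be its normal bundle. The normal cone $C$ of $Y_Z=f^{-1}Z$ in $\mathbb P^m_Z$ is closed in $N|_{Y_Z}$. Define $\alpha'$ as the image of $\alpha$ under the refined Gysin map
$$A_i(Z)\to A_{i+m}(\mathbb P^m_Z)\to A_{i+m}(C)\to A_{i+m}(N|_{Y_Z})\cong A_i(Y_Z).$$
The second arrow is specialization to the normal cone, a composite of basic operations [Ro, §11].

The group $A_i(Z)$ injects into $\bigoplus H_*(\kappa(z))$, the sum over the generic points of $Z$. So we may compute $f_*\alpha'$ at such a point $z$. Over $\kappa(z)$, multiplication by $\alpha_z$ is a morphism of cycle modules $K^M_*\to H_*$. Hence $(f_*\alpha')_z=\deg(f^![z])\,\alpha_z$, where $f^!$ is the refined Gysin map on ordinary Chow groups.

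Localize $X$ at $z$. The inclusion $\iota$ of $z$ is then a regular embedding. By [Fu, 6.2, 6.4, §20.1],
$$f_*f^![z]=f_*f^!\iota^![X]=f_*\iota^![Y]=\iota^!f_*[Y]=\delta[z].\qquad∎$$

## 3. Classes with normal crossings support

In this section we assume the following induction hypothesis.

**(I$_d$)** $A^c(O)=0$ for all $c>0$, all regular local rings $O$ of dimension $<d$ essentially of finite type over $\mathbb Z[1/\ell]$, and all theories over $O$.

**Lemma 3.1.** *Let $O$ be a regular local ring of dimension $\le d$, essentially of finite type over $R$. Let $t_1,\dots,t_r$ be part of a regular system of parameters. Then $A^c(O)\to A^c(O[1/t_1\cdots t_r])$ is injective for $c>0$.*

*Proof.* Put $t=t_r$, $s=t_1\cdots t_{r-1}$ and $\bar O=O/t$. By induction on $r$, it suffices to show that $A^c(O[1/s])\to A^c(O[1/st])$ is injective.

By (I$_d$) and repeated use of (1), we have $A^c(\bar O[1/s])=0$ for $c>0$. With (1), this settles $c\ge2$. With (H1), it reduces $c=1$ to the following claim: every $\epsilon\in H_{-1}(\bar O[1/s])$ is the residue along $t$ of an element of $A^0(O[1/st])$.

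Let $O^h$ be the henselization of $O$ along $(t)$. Then
$$H_{-1}(O^h[1/s])\cong H_{-1}(\bar O[1/s]).$$
This is (H2) when $r=1$. In general it follows by inverting the $t_i$ one at a time, using localization sequences and the five lemma. So $\epsilon$ lifts to $\epsilon'\in H_{-1}(O'[1/s])$ for a connected étale $O$-algebra $O'$ with $O'/t=\bar O$.

Let $F\subset F'$ be the fraction fields of $O$ and $O'$, and let $S$ be the normalization of $O$ in $F'$. Then $S$ is finite over $O$, and $\operatorname{Spec}O'$ is open in $\operatorname{Spec}S$. The subscheme $\operatorname{Spec}(O'/t)$ is finite over $O$, so it is closed in $\operatorname{Spec}S$. Let $\mathfrak p$ be its ideal and $\mathfrak n$ its closed point. Let $\Sigma$ be the union of $\operatorname{Spec}S\setminus\operatorname{Spec}O'$ and the closed points other than $\mathfrak n$. This closed set is disjoint from $V(\mathfrak p)$.

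Choose $\varphi\in S$ with $\varphi\equiv t\bmod\mathfrak p^2$ and $\varphi|_\Sigma=1$. At $\mathfrak n$, the element $\varphi$ is $t$ times a unit. At the other closed points it is a unit. Thus $\operatorname{div}\varphi=V(\mathfrak p)$.

Consider the residues of $\{\varphi\}\epsilon'$ at the height one primes of $S[1/s]$. At $\mathfrak p$ the residue is $\epsilon$. At a prime in $\Sigma$ it vanishes, because $\varphi$ reduces to 1. At any other prime it vanishes, because $\varphi$ is a unit and $\epsilon'$ is defined there. Hence $\operatorname{cor}_{F'/F}(\{\varphi\}\epsilon')$ is the required element. ∎

**Proposition 3.2.** *Let $\alpha\in A^c(X)$ with $c>0$. There are an $\ell'$-alteration $f:Y\to X$ with $Y$ regular, and a class $\beta\in H^c(Y,\mathcal F_Y)$, such that $f_*(\beta\cap[Y])=\deg(f)\,\alpha$.*

*Proof.* The class $\alpha$ comes from $A_{d-c}(Z)$ for a closed $Z$ of pure codimension $c$. Choose $f$ so that $f^{-1}Z$ lies in a strict normal crossings divisor $D$. Lemma 2.3 gives $\alpha'\in A^c(Y)$ that vanishes on $Y\setminus D$ and satisfies $f_*\alpha'=\deg(f)\alpha$. By Lemma 3.1, $\alpha'$ vanishes in $A^c(\mathcal O_{Y,y})$ for every $y\in Y$.

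Consider the complex of sheaves $\Phi=C^\bullet/\mathcal F_Y$ on $Y$. By (I$_d$) and (H1), its stalks are exact at all nonclosed points. Its cohomology sheaves are therefore direct sums of skyscraper sheaves at closed points. It follows that
$$\mathbb H^c(Y,\Phi)=\bigoplus_{y\text{ closed}}A^c(\mathcal O_{Y,y}).$$
The image of $\alpha'$ in this group is zero. Hence $\alpha'$ comes from $H^c(Y,\mathcal F_Y)$. ∎

## 4. Vanishing by linkage

A *test datum* $(\bar P,P,P_0,\beta)$ consists of:

- a smooth projective $X$-scheme $\bar P$ of pure relative dimension;
- open subsets $P_0\subset P\subset\bar P$ such that $(P_0)_k$ is dense in the closed fibre $\bar P_k$;
- a class $\beta\in H^c(P,\mathcal U)$ that vanishes on $P_0$.

Call a scheme *lci* if its local rings are complete intersections.

**Proposition 4.1.** *Suppose that $k$ is infinite, and let $(\bar P,P,P_0,\beta)$ be a test datum. Let $f:Y\to X$ be projective, with $Y$ lci of pure dimension $d$. For every $X$-morphism $g:Y\to P$,*
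$$f_*(g^*\beta\cap[Y])=0.$$

*Proof.* We use the following avoidance principle. Let $s$ be a section of a line bundle on an $X$-scheme, and let $v_1,\dots,v_m$ be sections generating the bundle at finitely many given points. Then $s+\sum a^iv_i$ vanishes at none of these points for some $a\in R$. Indeed, lifts of distinct elements of $k$ remain distinct in every residue field, and each point excludes only finitely many of them. Applying this to generic points, we can choose sections successively so that each lowers the dimensions of finitely many given subsets.

For a $d$-cycle $z$ on $P$ whose support is proper over $X$, let $\langle z\rangle\in A_{d-c}(X)$ be the push-forward of $\beta\cap z$ from that support. By Lemma 2.2(a), this is additive in $z$, and we must prove $\langle g_*[Y]\rangle=0$.

We argue for all test data at once, by induction on
$$e=\dim\bigl(Y_k\setminus g^{-1}P_0\bigr),\qquad\dim\emptyset=-1.$$
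If $e=-1$, then $g(Y)\subset P_0$ by properness, and $g^*\beta=0$.

Let $e\ge0$. After multiplying the test datum by a projective space, we may assume that $Y\to\bar P$ is a closed immersion and that $\bar P$ has relative dimension $n\ge1$. The immersion is regular of codimension $n$. Put $B=\bar P\setminus P$ and $B_0=\bar P\setminus P_0$. Their closed fibres have dimension $\le n-1$. Choose a line bundle $L$ such that $\mathcal I_Y\otimes L$ and $\mathcal I_B\otimes L$ are globally generated.

*Step 1: linking.* Let $b:\tilde P\to\bar P$ be the blow-up of $Y$. It is lci of pure dimension $d+n$, and its exceptional divisor $E$ is a $\mathbb P^{n-1}$-bundle over $Y$. Hence
$$\dim E=d+n-1,\qquad\dim(b^{-1}B)_k\le n-1,\qquad\dim(b^{-1}B_0)_k\le e+n-1.$$
The sections of $\mathcal I_Y\otimes L$ generate $b^*L(-E)$. Choose $n$ of them, $s=(s_1,\dots,s_n)$, so that their zero scheme $Y'\subset\tilde P$, as sections of $b^*L(-E)$, satisfies
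$$\dim Y'\le d,\qquad\dim(Y'\cap E)\le d-1,$$
$$(Y'\cap b^{-1}B)_k=\emptyset,\qquad\dim(Y'\cap b^{-1}B_0)_k\le e-1.$$
Since $\tilde P$ is Cohen–Macaulay, the sections form a regular sequence along $Y'$. So $Y'$ is empty or lci of pure dimension $d$. By properness, $b(Y')\subset P$. The induction hypothesis gives $\langle b_*[Y']\rangle=0$.

Let $V(s)\subset\bar P$ be the zero scheme of the $s_i$ as sections of $L$. Outside $Y$ it is isomorphic to $Y'\setminus E$. No component of $Y'$ lies in $E$. Also, $Y'\cap E$ has no point above a generic point of $Y$, so the $s_i$ generate $\mathcal I_Y$ at those generic points. Therefore $V(s)$ lies in $P$, has dimension $d$, and satisfies
$$[V(s)]=[Y]+b_*[Y'].$$
It remains to show that $\langle[V(s)]\rangle=0$.

*Step 2: moving the complete intersection.* The sections of $\mathcal I_B\otimes L$ generate $L$ on $P$. Choose $n$ of them, $t=(t_1,\dots,t_n)$, so that $V(s+t)\cap P$ has dimension $\le d$ and misses $(B_0\setminus B)_k$. Put
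$$T=V(s+\lambda t)\subset\bar P\times\mathbb A^1.$$
Since $t$ vanishes on $B$ and $V(s)\cap B=\emptyset$, the scheme $T$ lies in $P\times\mathbb A^1$. It is proper over $\mathbb A^1_X$. Its fibres at 0 and 1 are $T_0=V(s)$ and $T_1=V(s+t)$, and $T_1\subset P_0$ by properness.

For $a=0,1$, the dimension bound shows that $(s+\lambda t,\lambda-a)$ is a regular sequence along $T_a$. Let $z$ be the part of $[T]$ formed by the components meeting $T_0\cup T_1$. Then $z$ is a $(d+1)$-cycle and $z_a=[T_a]$. Lemma 2.2(b) gives $\langle[T_0]\rangle=\langle[T_1]\rangle$. The right side is zero because $\beta$ vanishes on $P_0$. ∎

## 5. Extending a class to a smooth scheme

**Proposition 5.1.** *Let $Y\to X$ be an $\ell'$-alteration with $Y$ regular. Let $\beta\in H^c(Y,\mathcal F_Y)$ with $c>0$. There are an $\ell'$-alteration $\pi:Y'\to Y$ with $Y'$ regular, a test datum $(\bar P,P,P_0,\beta_P)$, and an $X$-morphism $g:Y'\to P$, such that*
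$$g^*\beta_P=\pi^*\beta\quad\text{in }H^c(Y',\mathcal U).$$

Let $F=\kappa(Y)$, with separable closure $F^s$. Let $\Gamma$ be a Sylow pro-$\ell$ subgroup of $\operatorname{Gal}(F^s/F)$, with fixed field $F_\infty$. Finite subextensions of $F_\infty/F$ have degree prime to $\ell$.

For a valuation $v$ of $F^s$, write $O_v$ for its ring and $x(v)\in\mathbb P^1(\kappa(v))$ for the value of $x\in F^s$. Let $D_v\subset\Gamma$ be the stabilizer of $O_v$. The inertia group is
$$I_v=\{\sigma\in\Gamma:(\sigma x)(v)=x(v)\text{ for all }x\in F^s\}.$$

**Lemma 5.2.** *For every closed subgroup $J\subset I_v$, there is a valuation ring $O_w\supset O_v$ with $J\subset I_w$ and $N_\Gamma(J)\subset D_w$.*

*Proof.* The overrings of $O_v$ whose inertia group contains $J$ form a chain. Their union $O_w$ has the same property, and is maximal with it. Let $\tau\in N_\Gamma(J)$ and $w'=\tau w$. Then $O_{w'}$ is also maximal with this property.

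Let $O_u$ be the ring generated by $O_w$ and $O_{w'}$. It is $J$-stable, and its residue field $\Omega$ is separably closed. We claim that $J\subset I_u$. This is clear if $u$ equals $w$ or $w'$. Otherwise, $w$ and $w'$ induce independent, nontrivial, $J$-invariant valuations on $\Omega$. Their restrictions to $\Omega^J$ extend uniquely to the separable closure $\Omega$, so they are henselian and still independent. By F. K. Schmidt's theorem [EP, Theorem 4.4.1], a field with two such valuations is separably closed. Thus $\Omega^J=\Omega$, which proves the claim.

Maximality now gives $O_w=O_u=O_{w'}$. ∎

*Proof of Proposition 5.1.*

**Step 1. A finite model for $\beta$.**

Consider a finite family $(U_a,\gamma_a)_{a\in\Lambda}$, where $U_a\subset Y$ is a nonempty affine open and $\gamma_a\in H(F)$ lies in the image of $H(U_a)$. The *pattern* of $y\in Y$ is
$$u(y)=\{a\in\Lambda:y\in U_a\}.$$
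Let $S$ be the finite set of patterns that occur. Give it the topology generated by the sets $S_a=\{I\in S:a\in I\}$. Let $M\subset H(F)$ be the subgroup generated by the $\gamma_a$. Let $\mathcal F_S$ be the subsheaf of the constant sheaf $M$ on $S$ generated by the sections $\gamma_a$ over $S_a$.

As the family grows, the space $Y$ is the inverse limit of the spaces $S$, and $\mathcal F_Y=\varinjlim u^{-1}\mathcal F_S$. Cohomology commutes with such limits of spectral spaces [St, Tag 0A37]. So we can fix a family for which $\beta$ comes from a class $\beta_S\in H^c(S,\mathcal F_S)$.

**Step 2. Choice of a finite group.**

Take $X_0$, $G_0$ and $h$ from Lemma 2.1. Fix a point of $X_0(F^s)$ over $X$. It defines a homomorphism $\Gamma\to G_0$.

For a finite $\Gamma$-stable set $\Xi\subset F^s$, let $G_\Xi$ be the image of $\Gamma$ in $G_0\times\operatorname{Sym}(\Xi)$. This finite $\ell$-group acts faithfully on the smooth projective $X$-scheme
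$$E_\Xi=X_0\times(\mathbb P^1)^\Xi.$$
The chosen point of $X_0$ and the coordinates $(x)_{x\in\Xi}$ define a point $e\in E_\Xi(F^s)$. The Galois action of $\Gamma$ on $e$ agrees with its action through $G_\Xi$. The coordinates of $e$ are finite and distinct, so $e$ lies in the free locus.

We have $\Gamma=\varprojlim G_\Xi$, and hence $H(F_\infty)=\varinjlim h(G_\Xi)$. Choose $\Xi_0$ large enough for the following to hold:

- $\Xi_0$ contains a finite set $\Xi_a\subset F$ of $R$-algebra generators of $\mathcal O(U_a)$, for each $a$;
- the map $M\to H(F_\infty)$ lifts to a homomorphism $M\to h(G_{\Xi_0})$.

The second condition can be met because $M$ is finitely presented. Write $c_a$ for the image of $\gamma_a$, and also for its inflations. From now on $\Xi\supset\Xi_0$.

Call a subgroup $J\subset G_\Xi$ *$a$-good* if it maps trivially to $G_0$ and the restriction of $c_a$ to $N_{G_\Xi}(J)$ is inflated from $N_{G_\Xi}(J)/J$. Call a subgroup *$a$-admissible* if all its subgroups are $a$-good. The trivial group is $a$-admissible. If $\Xi'\supset\Xi$, every subgroup of $G_{\Xi'}$ whose image in $G_\Xi$ is $a$-good is itself $a$-good.

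Let $\mathfrak X_a$ be the set of valuations of $F^s$ whose ring contains $\mathcal O(U_a)$. For $v\in\mathfrak X_a$, let $I_{v,\Xi}\subset G_\Xi$ be the stabilizer of the specialization $e(v)\in E_\Xi(\kappa(v))$. These groups form an inverse system with limit $I_v$.

*Claim. For sufficiently large $\Xi$, the group $I_{v,\Xi}$ is $a$-admissible for all $a\in\Lambda$ and all $v\in\mathfrak X_a$.*

First fix $a$ and $v$, and suppose that no $I_{v,\Xi}$ is $a$-admissible. The subgroups of $I_{v,\Xi}$ that are not $a$-good then form an inverse system of nonempty finite sets. So there is a closed subgroup $J\subset I_v$ none of whose images $J_\Xi\subset G_\Xi$ is $a$-good.

Take $w$ as in Lemma 5.2. The henselization of $O_w\cap F_\infty$ contains $\mathcal O(U_a)$. Its fundamental group is $D_w/I_w$, and its fraction field has absolute Galois group $D_w$. By Lemma 2.1, $c_a|_{D_w}$ is inflated from $D_w/I_w$. Hence $c_a|_{N_\Gamma(J)}$ is inflated from $N_\Gamma(J)/J$. But
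$$N_\Gamma(J)=\varprojlim N_{G_\Xi}(J_\Xi),\qquad N_\Gamma(J)/J=\varprojlim N_{G_\Xi}(J_\Xi)/J_\Xi.$$
By continuity of $h$, some $J_\Xi$ is $a$-good. This is a contradiction.

Now $\mathfrak X_a$ is compact in the constructible topology, and $v\mapsto I_{v,\Xi}$ is locally constant for that topology. The open sets $\{v:I_{v,\Xi}\text{ is }a\text{-admissible}\}$ increase with $\Xi$, and we have just shown that they cover $\mathfrak X_a$. One of them is therefore all of $\mathfrak X_a$. This proves the claim.

Fix such a $\Xi$, and write $G=G_\Xi$ and $E=E_\Xi$.

**Step 3. A smooth model of $E/G$.**

Let $Z\subset E$ be the divisor where some coordinate is infinite, and let $Z^{\rm nf}$ be the nonfree locus. The pair $(E,Z)$ is log smooth over the excellent regular scheme $X$, which carries the trivial log structure. The action of $G$ is generically free, and it is tame because $\ell$ is invertible.

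Gabber's modification theorem [ILO, X, Theorem 1.1] applies under these hypotheses. It gives an equivariant projective modification $E'\to E$ such that $(E'/G,Z'/G)$ is log smooth over $X$, where $Z'$ is the preimage of $Z\cup Z^{\rm nf}$. Resolve this quotient by a log blow-up [Ni]. We obtain a projective birational map
$$Q\to E/G$$
with $Q$ smooth over $X$, such that the preimage $\partial Q$ of $(Z\cup Z^{\rm nf})/G$ is a relative strict normal crossings divisor. Let $\tilde Q$ be the normalization of $Q$ in $\kappa(E)$. It maps equivariantly to $E$, and it is a $G$-torsor over $Q\setminus\partial Q$.

Each $x\in\Xi_a$ is fixed by $\Gamma$, so its coordinate descends to a map $Q\to\mathbb P^1$. Let $Q_a$ be the set of points $t\in Q$ such that

- all coordinates indexed by $\Xi_a$ are finite at $t$, and
- some point $\tilde t\in\tilde Q$ above $t$ has $a$-admissible inertia group.

Inertia groups are upper semicontinuous, so $Q_a$ is open. It contains $Q\setminus\partial Q$. By Abhyankar's lemma, the conjugacy class of the inertia group is constant on each connected stratum of $\partial Q$. So $Q\setminus Q_a$ is a union of such strata. Its ideal $\mathfrak a_a$ is therefore *monomial*, meaning locally generated by monomials in the equations of the components of $\partial Q$.

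The generic $G$-torsor and $c_a$ define a class $\tilde\gamma_a\in H(\kappa(Q))$. The assignment $\gamma_a\mapsto\tilde\gamma_a$ extends to a homomorphism $M\to H(\kappa(Q))$. We claim that
$$\tilde\gamma_a\in\mathcal U(Q_a).\tag{2}$$
Let $t\in Q_a$, and choose $\tilde t$ as above, with inertia group $I$ and decomposition group $D$. Since $D\subset N_G(I)$, the class $c_a|_D$ is inflated from $D/I$. Over $\operatorname{Frac}\mathcal O^h_{Q,t}$ the torsor reduces to $D$, and its quotient by $I$ extends to an étale $D/I$-torsor over $\mathcal O^h_{Q,t}$. By Lemma 2.1, the restriction of $\tilde\gamma_a$ comes from $H(\mathcal O^h_{Q,t})$. Now (2) follows from §2.2.

**Step 4. Mapping an alteration of $Y$ to $Q$.**

The image of $e$ is an $F_\infty$-point of $E/G$, lying in the regular locus. A regular point is the centre of a valuation with the same residue field. So this point lifts to $q\in Q(F_\infty)$, and $q$ lies outside $\partial Q$. The torsor at $q$ is given by $\Gamma\to G$. Hence $q^*\tilde\gamma_a=\gamma_a$ in $H(F_\infty)$.

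The point $q$ and these finitely many equalities descend to a finite subextension $F_1$ of $F_\infty/F$. Normalize in $F_1$ the closure of the image of $\operatorname{Spec}F_1\to Y\times_XQ$. This gives an $\ell'$-alteration $\pi_1:Y_1\to Y$ and a map $g_1:Y_1\to Q$. We claim that
$$g_1^{-1}Q_a=\pi_1^{-1}U_a.\tag{3}$$

Let $y\in Y_1$, and choose a valuation $v$ of $F^s$ centred at $y$. If $g_1(y)\in Q_a$, then $\Xi_a\subset O_v$, so $\pi_1(y)\in U_a$.

Conversely, suppose that $\pi_1(y)\in U_a$. Then $v\in\mathfrak X_a$, and the coordinates indexed by $\Xi_a$ are finite at $g_1(y)$. Lift $q$ to the $F^s$-point of $\tilde Q$ that maps to $e$. Its specialization under $v$ lies above $g_1(y)$ and maps to $e(v)$. Its inertia group is thus contained in $I_{v,\Xi}$, and is $a$-admissible by Step 2. This proves (3).

**Step 5. Removing extra patterns.**

A point $t\in Q$ has the pattern $\{a:t\in Q_a\}$, which need not belong to $S$. Let $I\subset\Lambda$ with $I\notin S$. Then $I\ne\Lambda$, since $\Lambda$ is the pattern of the generic point of $Y$. Define nonzero monomial ideals
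$$\mathfrak b_I=\prod_{a\in I}\mathfrak a_a,\qquad\mathfrak c_I=\sum_{a\notin I}\mathfrak a_a.$$
The points with pattern $I$ form the set $V(\mathfrak c_I)\setminus V(\mathfrak b_I)$. By (3), this set has empty preimage in $Y_1$. So there is an $N\ge1$ with $\mathfrak b_I^N\mathcal O_{Y_1}\subset\mathfrak c_I\mathcal O_{Y_1}$ for all such $I$.

Choose a log blow-up $\bar P\to Q$ that makes all the ideals $\mathfrak c_I$ and $\mathfrak c_I+\mathfrak b_I^N$ invertible. After a further log blow-up, $\bar P$ is smooth and projective over $X$ with relative normal crossings boundary. The map is an isomorphism over $P_0:=Q\setminus\partial Q$, and $P_0$ is dense in every fibre of $\bar P$.

On $\bar P$, write $\mathfrak c_I=\mathfrak d_I\cdot(\mathfrak c_I+\mathfrak b_I^N)$ with $\mathfrak d_I$ an invertible ideal. Put
$$P=\bar P\setminus\bigcup_{I\notin S}V(\mathfrak d_I).$$
Then $P_0\subset P$. On $P$ we have $\mathfrak b_I^N\subset\mathfrak c_I$, so no pattern outside $S$ occurs. Patterns therefore define a continuous map $u_P:P\to S$.

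Resolve the rational map $Y_1\dashrightarrow\bar P$ by the closure of its graph, and apply Gabber's alteration theorem. We get an $\ell'$-alteration $\pi:Y'\to Y$ with $Y'$ regular, and a map $g:Y'\to\bar P$ compatible with $g_1$. On $Y'$, the ideals $\mathfrak c_I$ and $\mathfrak c_I+\mathfrak b_I^N$ are equal and invertible. So $\mathfrak d_I\mathcal O_{Y'}=\mathcal O_{Y'}$, and $g(Y')\subset P$. By (3), $u_P\circ g=u\circ\pi$.

By (2), the homomorphism $\gamma_a\mapsto\tilde\gamma_a$ defines a map of sheaves $u_P^{-1}\mathcal F_S\to\mathcal U_P$. Let $\beta_P\in H^c(P,\mathcal U)$ be the resulting image of $\beta_S$. It vanishes on $P_0$, because $u_P$ is constant there and $c>0$.

Finally, $g^*\tilde\gamma_a$ and $\pi^*\gamma_a$ agree at the generic point of $Y'$ by Step 4, so they agree on $\pi^{-1}U_a$. Thus $g^*\beta_P$ and $\pi^*\beta$ are obtained from $\beta_S$ by the same map of spaces and the same map of sheaves. They are equal. ∎

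## 6. Theorems B and C for rings essentially of finite type

We prove $A^c(R)=0$ for $c>0$ by induction on $d$. The case $d=0$ is trivial. Assume (I$_d$).

We first reduce to an infinite residue field. The ring $R'=R[\lambda]_{\mathfrak mR[\lambda]}$ is regular local of dimension $d$, with residue field $k(\lambda)$. We claim that $A^c(R)\to A^c(R')$ is injective. If $\alpha$ lies in the kernel, its pullback $\alpha_V$ vanishes on some open $V\subset\mathbb A^1_X$ that meets the closed fibre. Choose a monic polynomial $\varphi$, of degree prime to $\ell$, whose reduction has all its zeros in $V_k$. Its zero scheme is finite over $X$ and lies in $V$. The push-forward of $\partial(\{\varphi\}\alpha_V)$ from this zero scheme is $\deg(\varphi)\alpha$, as one checks over each point of $X$. Since $\alpha$ is $\ell$-power torsion, $\alpha=0$.

So assume that $k$ is infinite, and let $\alpha\in A^c(X)$. Choose $f$ and $\beta$ by Proposition 3.2, and then $\pi$, $g$ and $\beta_P$ by Proposition 5.1. Lemma 2.2(a) and Proposition 4.1 give
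$$\deg(\pi)\deg(f)\,\alpha=(f\pi)_*(\pi^*\beta\cap[Y'])=(f\pi)_*(g^*\beta_P\cap[Y'])=0.$$
Both degrees are prime to $\ell$. Hence $\alpha=0$. ∎

## 7. Theorem A for rings essentially of finite type

Let $2\in R^\times$, and let $\mathsf W^\bullet$ be the unaugmented Gersten–Witt complex. We use four known results.

**(W1)** If $H^c(\mathsf W^\bullet)=0$ for all $c>0$, then $W(R)=H^0(\mathsf W^\bullet)$. This follows from the spectral sequence of [BW].

**(W2)** The groups $I^{q-c}(\kappa(x))$, for $x\in X^{(c)}$, form a subcomplex $\mathsf I_q\subset\mathsf W^\bullet$ [Gi]. Here $I^r=W$ for $r\le0$. By the Milnor conjectures [V, OVV], $\mathsf I_q/\mathsf I_{q+1}$ is the Gersten complex of $H^q_{\text{ét}}(-,\mathbb Z/2)$; see [J2].

**(W3)** If $F$ is a field of characteristic $\neq2$ and $q>\operatorname{vcd}_2F$, the signature identifies $I^q(F)$ with the group of continuous functions $\operatorname{Sper}F\to2^q\mathbb Z$ [AK; J3, §2].

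**(W4)** Since $R$ is excellent, $\mathsf W^\bullet[1/2]$ is exact in positive degrees [J1, §5].

By (W2) and §6, for every $q\geq 0$ the map
$$H^c(\mathsf I_{q+1})\to H^c(\mathsf I_q)\tag{4}$$
is surjective for $c\ge1$ and injective for $c\ge2$.

The residue fields of $X$ have bounded virtual cohomological dimension. Fix $q$ so large that (W3) applies to every term of $\mathsf I_q$. We show that (4) is then also injective for $c=1$. It suffices to prove that
$$H^0(\mathsf I_q)\to H^0(\mathsf I_q/\mathsf I_{q+1})=H^q_{\text{ét}}(R,\mathbb Z/2)$$
is surjective, where the equality comes from §6.

A class $\xi$ in the target defines a locally constant function $\operatorname{Sper}R\to\{0,1\}$, by restriction to real closed fields [Sch, §7]. By (W3), there is $\psi\in I^q(K)$ whose signature is $2^q$ times this function. Again by (W3), its image in $H^q(K,\mathbb Z/2)$ is $\xi_K$.

Let $x\in X^{(1)}$, and let $\zeta$ be an ordering of $\kappa(x)$. There are two orderings $\eta_\pm$ of $K$ that specialize to $\zeta$, distinguished by the sign of a uniformizer. Checking on rank one forms gives
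$$2\operatorname{sign}_\zeta(\partial_x\psi)=\operatorname{sign}_{\eta_+}\psi-\operatorname{sign}_{\eta_-}\psi.$$
The right side is zero by local constancy. By (W3), $\partial_x\psi=0$. So $\psi\in H^0(\mathsf I_q)$, which proves surjectivity.

Multiplication by 2 is an isomorphism $\mathsf I_q\to\mathsf I_{q+1}$, by (W3). Since (4) is bijective, 2 acts invertibly on $H^c(\mathsf I_q)$ for $c>0$. But $\mathsf I_q[1/2]=\mathsf W^\bullet[1/2]$, so these groups vanish by (W4). Surjectivity of (4) for the smaller indices now gives $H^c(\mathsf W^\bullet)=0$ for $c>0$. Apply (W1). ∎

## 8. Arbitrary regular local rings

We prove Theorems A, B and C in general by induction on $\dim R$. In this section $H$ may also denote the Witt group, with $H_{-1}=W$ and $A^c$ the cohomology of $\mathsf W^\bullet$. The sequence (1) holds in that case too, by dévissage [BGPW]. By (H1) and (W1), it suffices to prove $A^c(R)=0$ for $c>0$. Let $\dim R>0$, and choose $t\in\mathfrak m\setminus\mathfrak m^2$.

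By Popescu's theorem [Po], $R$ is a filtered colimit of regular local rings $R_i$ essentially of finite type over $\mathbb Z$. After localizing and passing to a cofinal system, we may assume that the maps are local, that the relevant prime is invertible in each $R_i$, and that $t$ and the coefficients are defined over each $R_i$. Then $t$ is a regular parameter of $R_i$. Put $U=\operatorname{Spec}R[1/t]$ and $U_i=\operatorname{Spec}R_i[1/t]$.

By §§6–7 and (1), we have $A^c(U_i)=0$ for $c>0$, and the residue map $H(U_i)\to H_{-1}(R_i/t)$ is surjective. For Witt groups, this surjectivity is seen directly: $\langle tu\rangle$ has residue $\langle\bar u\rangle$ for every unit $u$.

Let $\mathcal H$ be the Zariski sheafification of $H$. The Gersten complex is a flasque resolution of $\mathcal H$ on each $U_i$. It is also one on $U$, by induction, since all local rings of $U$ have dimension less than $\dim R$. Both $H$ and Zariski cohomology commute with the limit. Hence, for $c>0$,
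$$A^c(U)=H^c(U,\mathcal H)=\varinjlim H^c(U_i,\mathcal H)=\varinjlim A^c(U_i)=0.$$
Passing to the limit also shows that $H(U)\to H_{-1}(R/t)$ is surjective.

By induction, $A^0(R/t)=H_{-1}(R/t)$ and $A^c(R/t)=0$ for $c>0$. The sequence (1) now gives $A^c(R)=0$ for every $c>0$. This completes the proofs of Theorems A, B and C. ∎
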